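\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand\R{{\mathbb R}}
\newcommand\E{{\mathcal E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{rmq}{Remark}[section]
\numberwithin{equation}{section}

\title{Large data for the energy critical Schr\"odinger equation in $5D$ non-trapping domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the defocusing energy critical Schr\"odinger equation is globally well posed in $H^1_0(\Omega)$, for data of any size, when $\Omega\subset\R^5$ is the exterior of a smooth non-trapping obstacle of finite type. All solutions scatter if the obstacle is star-shaped. No convexity is assumed. The proof rests on linear and bilinear space-time estimates below $L^4$, obtained from a Monge-Amp\`ere multiplier.
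\end{abstract}

\section{Introduction}
In $\R^d$, finite energy solutions of the defocusing energy critical Schr\"odinger equation are global and scatter. This was proved by Bourgain \cite{Bo} for radial data in low dimensions, and in general in \cite{CKSTT,RV,Vi}. Outside an obstacle much less is known. Following the local smoothing estimates of Burq, G\'erard and Tzvetkov \cite{BGT}, work has gone in two directions:
\begin{itemize}
\item for general non-trapping obstacles, Planchon and Vega \cite{PV} obtained a scale invariant $L^4_{t,x}$ estimate, and Ivanovici and Planchon \cite{IP} solved the three dimensional critical problem locally in time, or for small data. Blair, Smith and Sogge \cite{BSS} then proved the scale invariant $L^p_tL^q_x$ estimates in the range $1/p+1/q\le1/2$, for all $d\ge3$;
\item for strictly convex obstacles, Ivanovici \cite{Iv} proved all non-endpoint Strichartz estimates, and Killip, Visan and Zhang \cite{KVZ} obtained large data scattering for $d=3$. See also \cite{LSZ} for radial data outside a ball, and \cite{Do} for $d=4$.
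\end{itemize}
Without convexity there are two difficulties. First, the interaction of waves of comparable frequencies requires a scale invariant estimate in $L^{2d/(d-2)}_{t,x}$. The diagonal estimates of \cite{PV,BSS} stop at $L^4$, which is not enough as soon as $d=5$. In that dimension we know of no earlier local well-posedness result outside a non-convex obstacle. Second, rays may refocus, and there is no dispersive estimate on which to base a large data argument.

We overcome both difficulties for $d=5$, as follows:
\begin{itemize}
\item we use the Brenier map of the density $|u|^2$ as a virial multiplier. This gives an $L^{2+6/d}_{t,x}$ estimate in every dimension, and the boundary enters only through the $L^2$ norm of the normal derivative;
\item we apply the same inequality to a pair of solutions, in order to control a high frequency wave against a power smaller than two of a low frequency wave. The local theory follows;
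\item we show that a concentrated linear wave does not concentrate again, because the lengths of the rays joining two points form a null set. An induction on energy then reduces the large data problem to Visan's theorem in $\R^5$ \cite{Vi}.
\end{itemize}
Several ideas are borrowed. Testing the conservation laws of a gas against a Monge-Amp\`ere potential is Serre's compensated integrability \cite{Se}. It requires a positive stress tensor, which the Schr\"odinger equation does not have. We recover positivity by differentiating the Monge-Amp\`ere equation twice, as in Caffarelli's contraction theorem and in the work of Kolesnikov \cite{Ko}. Our function spaces come from \cite{KT,HHK,HTT}. Removing a bubble to lower the energy is Bourgain's method \cite{Bo}. Extinction lemmas appear in \cite{IoPa,KVZ,Jao}, and the observation that the spread of speeds prevents refocusing is attributed to Tataru in \cite{Jao}.

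\begin{rmq}
Two questions are not settled here. Our estimates become borderline for $d=6$, and we claim nothing about the nonlinear problem for $d\ge6$. Scattering is expected in all non-trapping geometries (see \cite{LS}), but we prove it for large data only in the star-shaped case.
\end{rmq}

\section{Statement of results}
Let $\Theta\subset\R^d$ be a smooth compact obstacle with connected exterior $\Omega$. We write $\Delta$ for the Dirichlet Laplacian, $\Delta_0$ for the Laplacian of $\R^d$, and $\nu$ for the unit normal pointing into $\Omega$. Functions on $\Omega$ are extended by zero. Rays are the generalized rays of Melrose and Sj\"ostrand \cite{MS}. The obstacle is \emph{non-trapping} if rays leave any ball in a uniformly bounded time, and \emph{star-shaped} if $x\cdot\nu\ge0$ on $\partial\Omega$. It is of \emph{finite type} if no straight line has contact of infinite order with $\partial\Omega$. Every real analytic obstacle is of finite type.

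For $d=5$ we consider
\begin{equation}\label{nls}
i\partial_tu+\Delta u=\pm F(u),\quad F(u)=|u|^{\frac43}u,\quad u_{|\partial\Omega}=0,\quad u_{|t=0}=u_0.
\end{equation}
Solutions are taken in a space $Y(I)\subset C(I;H^1_0)\cap L^{14/3}(I\times\Omega)$, defined in Section \ref{sloc}. A solution \emph{scatters} if $e^{-it\Delta}u(t)$ converges in $H^1_0$ as $t\to\pm\infty$.

\begin{thm}\label{tloc}
Let $\Theta\subset\R^5$ be non-trapping and $u_0\in H^1_0(\Omega)$. For either sign, there is $T>0$ such that \eqref{nls} has a unique solution in $Y([-T,T])$. If $\|u_0\|_{H^1}$ is small, the solution is global and scatters.
\end{thm}

Our main results concern large data in the defocusing case.

\begin{thm}\label{tglob}
Let $\Theta\subset\R^5$ be non-trapping and of finite type, and take the $+$ sign in \eqref{nls}. For every $u_0\in H^1_0(\Omega)$ the solution is global, and on every interval $I$ of length one
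\begin{equation}\label{bound}
\|u\|_{L^{14/3}(I\times\Omega)}\le C(\Omega,\|u_0\|_{H^1}).
\end{equation}
\end{thm}

\begin{thm}\label{tscat}
If moreover $\Theta$ is star-shaped, then \eqref{bound} holds with $I=\R$, and every solution scatters.
\end{thm}

\section{Space-time estimates}
Let $P_N$, $N=1,2,4,\dots$, be a smooth dyadic partition of unity in $\sqrt{-\Delta}$. A function \emph{has frequency $N$} if its spectrum lies in $[N/2,2N]$, or in $[0,2]$ when $N=1$. The Dirichlet heat kernel is bounded by the free one. It follows that the kernel of $P_N$ is $O(N^d\langle N|x-y|\rangle^{-k})$ for all $k$, and that the Bernstein and square function inequalities hold \cite{DOS,IP2}. By elliptic regularity, $\|\nabla f\|_r\lesssim N\|f\|_r$ if $f$ has frequency $N$ and $1<r<\infty$. Functions may take values in a Hilbert space, whose norm is written $|\cdot|$.

\begin{thm}\label{tlin}
Let $d\ge3$. Assume that $\Theta$ is smooth and non-trapping, or that $\Theta=\{|x|\le r(x/|x|)\}$ with $r$ positive and Lipschitz. Then
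\begin{equation}\label{lin}
\int_\R\int_\Omega|e^{it\Delta}u_0|^{2+\frac6d}\lesssim\|u_0\|_2^{1+\frac6d}\|u_0\|_{H^1}.
\end{equation}
\end{thm}

\begin{thm}\label{tbil}
Let $\Theta\subset\R^5$ be smooth and non-trapping. There is $C_0$ such that, if $u,v$ are Hilbert-valued linear solutions of frequencies $N$ and $M\le N/C_0$, then
\begin{equation}\label{bil}
\int_\R\int_\Omega|v|^{\frac43}\big(|\nabla u|^2+|u|^2\big)\lesssim\Big(\frac MN\Big)^{\frac13}\big(M\|v(0)\|_2\big)^{\frac43}\big(N\|u(0)\|_2\big)^2.
\end{equation}
\end{thm}

\subsection{Proof of Theorem \ref{tlin}}
To a Hilbert-valued function $w$ we attach
$$\rho=|w|^2,\quad J=2\im\langle\nabla w,w\rangle,\quad\Sigma_{jk}=\re\langle\partial_jw,\partial_kw\rangle,\quad\Pi=\min_{c\in\mathbb C^d}|\nabla w-cw|^2.$$
Where $\rho>0$ the minimum is attained at $c=(\nabla\rho+iJ)/2\rho$. The matrix
$$P:=4\Sigma-\rho^{-1}(J\otimes J+\nabla\rho\otimes\nabla\rho)=4\big(\re\langle\partial_jw-c_jw,\partial_kw-c_kw\rangle\big)_{jk}$$
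is nonnegative and has trace $4\Pi$. A smooth solution of the linear Dirichlet problem satisfies, in $\mathcal D'(\R\times\R^d)$,
\begin{equation}\label{laws}
\partial_t\rho+\dv J=0,\qquad\partial_tJ+\dv(4\Sigma-D^2\rho+p\,\mathrm{Id})=\mu,
\end{equation}
with $p=0$ and $\mu=2|\partial_\nu w|^2\nu\,d\sigma\,dt$. Indeed, $4\Sigma$ jumps by $4|\partial_\nu w|^2\nu\otimes\nu$ across $\partial\Omega$, and $D^2\rho$ jumps by half of this. For the defocusing equation \eqref{nls}, one has $p=\frac45|w|^{10/3}$. We write $\|\mu\|$ for the total mass of $|\mu|$.

\begin{prop}\label{pma}
Let $w\in L^\infty(I;H^1(\R^d))$ be Hilbert-valued, with $\int\rho\,dx=1$. Assume that \eqref{laws} holds with $0\le p\in L^\infty_tL^1_x$ and a finite measure $\mu$. Then
$$\int_I\int_{\R^d}\rho^{1+\frac3d}+\rho\,\Pi^{\frac3{d+2}}\le C_d\big(\|J\|_{L^\infty_tL^1_x}+\|\mu\|\big).$$
\end{prop}
The proof is given in Subsection \ref{sma}. To estimate $\mu$, we test \eqref{laws} against a vector field $\xi(x)$:
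\begin{equation}\label{vir}
\frac d{dt}\int\xi\cdot J=\int\big(4\nabla\xi:\Sigma-\rho\,\Delta\dv\xi+p\dv\xi\big)+2\int_{\partial\Omega}\xi\cdot\nu\,|\partial_\nu w|^2.
\end{equation}
For a non-trapping obstacle and $\chi\in C_c^\infty(\R^d)$, one has $\|\chi e^{it\Delta}u_0\|_{L^2(\R;H^1)}^2\lesssim\|u_0\|_2\|u_0\|_{H^1}$ by \cite[Prop.~2.7]{BGT}. Taking $\xi$ compactly supported and equal to $\nu$ on $\partial\Omega$, we find, as in \cite{PV},
\begin{equation}\label{force}
\|\mu\|\lesssim\|u_0\|_2\|u_0\|_{H^1}.
\end{equation}
Proposition \ref{pma} and homogeneity give \eqref{lin}, first for $u_0\in C^\infty_c(\Omega)$ and then by density.

In the Lipschitz case, approximate $r$ from above by a decreasing sequence of smooth, uniformly Lipschitz functions. On the corresponding boundaries $x\cdot\nu\ge c>0$. Since $\langle x\rangle$ is convex and $-\Delta^2\langle x\rangle>0$, the choice $\xi=\nabla\langle x\rangle$ gives \eqref{force} with a uniform constant. The domains increase to $\Omega$, so the propagators converge strongly, and Fatou's lemma concludes.\qed

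We record one more consequence of \eqref{vir} and \eqref{force}. With $\xi=N^{-1}\nabla\langle N(x-y)\rangle$ we get, uniformly in $y$,
\begin{equation}\label{ball}
\int_\R\int_{|x-y|\le R/N}|e^{it\Delta}u_0|^2\lesssim_RN^{-3}\|u_0\|_2\|u_0\|_{H^1}.
\end{equation}

\subsection{Proof of Theorem \ref{tbil}}
We first replace $|u|^2$ and $|v|^2$ by slowly varying densities. Set
$$\mathbf u=\big(8^{-|k|}(-\Delta/N^2)^ku\big)_{k\in\mathbb Z},\qquad\mathbf v=\big(8^{-k}(-\Delta/M^2)^ke^{-\Delta/M^2}v\big)_{k\ge0}.$$
These are linear solutions with $L^2$ norms comparable to those of $u$ and $v$. By homogeneity we may assume $\|\mathbf u\|_2^2=\|\mathbf v\|_2^2=1/2$. At each point of $\Omega$,
$$|\Delta\mathbf u|\le8N^2|\mathbf u|,\qquad|\nabla\Delta^{-1}\mathbf u|\le8N^{-2}|\nabla\mathbf u|,\qquad|\Delta\mathbf v|\le8M^2|\mathbf v|.$$
Let $K(x)=cM^5e^{-\langle Mx\rangle}$, with $\int K=1$, and note that $|\nabla K|\le MK$. Consider the Hilbert-valued functions
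$$w_1(x)=\big(K(z)^{1/2}\mathbf u(x-z)\big)_{z\in\R^5},\qquad w_2(x)=\big(K(z)^{1/2}\mathbf v(x-z)\big)_{z\in\R^5}.$$
Their fields $\rho_i,J_i,\Sigma_i$ are the convolutions with $K$ of those of $\mathbf u$ and $\mathbf v$. They satisfy \eqref{laws}, with $\|J_i\|_{L^\infty L^1}+\|\mu_i\|\lesssim N$. Each $\rho_i$ varies by a bounded factor on balls of radius $1/M$.

Integrate by parts in $\int K(x-\cdot)|\nabla\mathbf u|^2$, in $\int K(x-\cdot)\langle\Delta\Delta^{-1}\mathbf u,\mathbf u\rangle$ and in $\int K(x-\cdot)|\nabla\mathbf v|^2$. The pointwise bounds above and the Cauchy-Schwarz inequality give
\begin{equation}\label{env}
|\nabla w_1|^2\simeq N^2\rho_1,\qquad|\nabla w_2|^2\lesssim M^2\rho_2.
\end{equation}
The heat kernel bound gives $|v|^2\lesssim\rho_2$, and $\rho_2^{2/3}\lesssim K*\rho_2^{2/3}$ by slow variation. Therefore the left side of \eqref{bil} is at most $CN^2\iint\rho_1\rho_2^{2/3}$. We estimate this integral by interpolating between two bounds.

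Apply Proposition \ref{pma} to $w=(w_1,w_2)$. Let $\delta$ be a small constant. By \eqref{env}, if $|c|\le\delta N$ then $|\nabla w_1-cw_1|^2\gtrsim N^2\rho_1$. If $|c|\ge\delta N$ and $C_0$ is large, then $|\nabla w_2-cw_2|^2\gtrsim N^2\rho_2$. Thus $\Pi\gtrsim N^2\min(\rho_1,\rho_2)$. Since $(\rho_1+\rho_2)\min(\rho_1,\rho_2)^{3/7}\ge\rho_1\rho_2^{3/7}$, we obtain
\begin{equation}\label{b1}
\iint\rho_1\rho_2^{3/7}\lesssim N^{1/7}.
\end{equation}

The second bound is the bilinear virial estimate of \cite{PV}. Let $a(x)=M^{-1}\langle Mx\rangle$ and
$$\mathcal I(t)=\iint\nabla a(x-y)\cdot\big(J_1(x)\rho_2(y)-\rho_1(x)J_2(y)\big)\,dx\,dy=O(N).$$
By \eqref{laws}, $\mathcal I'$ is the sum of three terms. The first comes from $\mu_1,\mu_2$ and has time integral $O(N)$. The second is $-2\iint\Delta^2a(x-y)\rho_1(x)\rho_2(y)\ge0$. The third is $\iint D^2a(x-y):Q$, where
$$Q=4\rho_2(y)\Sigma_1(x)+4\rho_1(x)\Sigma_2(y)-2J_1(x)\otimes J_2(y).$$
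As $|J_i\cdot e|^2\le4\rho_i\Sigma_i(e,e)$, we have
$$Q(e,e)\ge4\big(\sqrt{\rho_2\Sigma_1(e,e)}-\sqrt{\rho_1\Sigma_2(e,e)}\big)^2\ge2\rho_2\Sigma_1(e,e)-4\rho_1\Sigma_2(e,e).$$
So $Q\ge0$, and $\tr Q\gtrsim N^2\rho_1(x)\rho_2(y)$ by \eqref{env}. Moreover $D^2a\ge0$ everywhere and $D^2a\gtrsim M$ on $\{|x|\le1/M\}$. Using slow variation again,
\begin{equation}\label{b2}
\iint\rho_1\rho_2\lesssim M^4N^{-1}.
\end{equation}
H\"older's inequality with weights $7/12$ and $5/12$ in \eqref{b1} and \eqref{b2} gives $\iint\rho_1\rho_2^{2/3}\lesssim M^{5/3}N^{-1/3}$. This proves \eqref{bil}.\qed

\subsection{Proof of Proposition \ref{pma}}\label{sma}
We may assume that $I$ is bounded. Mollify $\rho,J,\Sigma,p,\mu$ in $(t,x)$, shrinking $I$ slightly, and periodize them to the torus $\R^d/L\mathbb Z^d$. Then divide by two and add the constant $\frac12L^{-d}$ to $\rho$. The linear equations \eqref{laws} are preserved. The new fields again come from a Hilbert-valued function, made of translates of $w$ and a constant. The new $\rho$ and $\Pi$ are at least half the mollifications of the old ones, and the new $\rho$ is smooth, positive and of mass one.

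It is enough to prove the estimate on the torus with an error that vanishes as $L\to\infty$. The mollification is then removed by Fatou's lemma.

For each $t$ there is a unique smooth periodic $\phi$ of mean zero such that
$$H:=L^{-1}\mathrm{Id}+D^2\phi>0,\qquad\det H=\rho;$$
see \cite{CL}. It is smooth in $t$ by the implicit function theorem. Since $\phi$ is $L$-periodic and $\partial_j^2\phi\ge-1/L$, we have $|\partial_j\phi|\le1$. The cofactor matrix $\rho H^{-1}$ is divergence free. Put $h=\log\rho$. The stress in \eqref{laws} equals $\rho^{-1}J\otimes J-\rho D^2h+P+p\,\mathrm{Id}$, so that
\begin{equation}\label{id}
\frac d{dt}\int\nabla\phi\cdot J=A_1+A_2+\int H:(P+p\,\mathrm{Id})+\int\nabla\phi\cdot\mu-\frac1L\int(4\tr\Sigma+dp),
\end{equation}
where
$$A_1=\int\nabla\phi_t\cdot J+\rho^{-1}H(J,J),\qquad A_2=-\int\rho\,H:D^2h.$$

Differentiating $\det H=\rho$ in time shows that $G=J+\rho H^{-1}\nabla\phi_t$ is divergence free. Hence $\int G\cdot\nabla\phi_t=0$, and
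$$A_1=\int\rho^{-1}H(G,G)\ge0.$$

For $A_2$ we differentiate $h=\log\det H$ in space. With the summation convention and $H^{-1}=(H^{ij})$,
$$h_a=H^{ij}\phi_{ija},\qquad h_{ab}=H^{ij}\phi_{ijab}-H^{ik}H^{jl}\phi_{ija}\phi_{klb}.$$
We integrate the fourth order term by parts, using $\partial_i(\rho H^{ij})=0$:
$$A_2=\int\rho\big(H^{ij}\phi_{abi}\phi_{abj}+H_{ab}H^{ik}H^{jl}\phi_{ija}\phi_{klb}\big).$$
At a given point, choose an orthonormal basis in which $H$ is diagonal, with eigenvalues $\lambda_i$. The integrand is then $\rho\,\mathcal Q$, where
$$\mathcal Q=\sum_{a,b,i}\frac{\phi_{abi}^2}{\lambda_i}+\sum_{a,i,j}\frac{\lambda_a\phi_{ija}^2}{\lambda_i\lambda_j}.$$
In particular $\lambda_ah_a^2\le d\,\mathcal Q$ for each $a$.

Let $A_3=\int\rho\tr H^3$. Another integration by parts gives
$$A_3-\frac1L\int\rho\tr H^2=\int\rho\,H^2:D^2\phi=-\int\nabla\phi\cdot\dv(\rho H^2).$$
In the same basis, the $a$-th component of $\rho^{-1}\dv(\rho H^2)$ is
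$$\lambda_a^2h_a+\sum_b(\lambda_a+\lambda_b)\phi_{abb}=O\big(\lambda_{\max}^{3/2}\mathcal Q^{1/2}\big),$$
because $\phi_{abb}^2\le\min(\lambda_a,\lambda_b)\mathcal Q$. Therefore $A_3\lesssim(A_3A_2)^{1/2}+L^{-1}A_3^{2/3}$, and so $A_3\lesssim A_2+L^{-3}$.

Integrating \eqref{id} in time, we conclude that
$$\int_I\int\rho\lambda_{\max}^3+H:P\lesssim\|J\|_{L^\infty L^1}+\|\mu\|+o_{L\to\infty}(1).$$
Finally, $\det H=\rho$ gives $\lambda_{\max}\ge\rho^{1/d}$ and $\lambda_{\min}\ge\rho\lambda_{\max}^{1-d}$. The integrand is thus at least $\rho(\lambda_{\max}^3+\Pi\lambda_{\max}^{1-d})$, which dominates both $\rho^{1+3/d}$ and $\rho\,\Pi^{3/(d+2)}$.\qed

\section{Local existence}\label{sloc}
From now on $d=5$, and $\Theta$ is smooth and non-trapping.

\begin{dfn}
For right-continuous $w:I\to L^2$, let
$$\|w\|_V=\sup_t\|w(t)\|_2+\sup_{t_0<\dots<t_m}\Big(\sum_k\|e^{-it_k\Delta}w(t_k)-e^{-it_{k-1}\Delta}w(t_{k-1})\|_2^2\Big)^{\frac12},$$
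$$\|w\|_Y^2=\sum_NN^2\|P_Nw\|_V^2,\qquad\|w\|_Z^{10/3}=\sum_NN^2\|P_Nw\|_{L^{10/3}(I\times\Omega)}^{10/3}.$$
We denote by $Y(I)$ the space of $w\in C(I;H^1_0)$ with $\|w\|_Y<\infty$. We also set
$$\|w\|_X=\inf\sum_i\|w_i\|_Y^{7/8}\|w_i\|_Z^{1/8},$$
the infimum being over finite decompositions $w=\sum w_i$.
\end{dfn}

If $w\in Y(I)$, then $e^{-it\Delta}w(t)$ has limits in $H^1_0$ at the ends of $I$. In the Appendix we deduce from Theorem \ref{tlin} that
\begin{equation}\label{Lq}
\|P_Nw\|_{L^q_{t,x}}\lesssim N^{\frac52-\frac7q}\|P_Nw\|_V,\qquad q\ge16/5.
\end{equation}
Hence $\|w\|_Z\lesssim\|w\|_X\lesssim\|w\|_Y$. The square function inequality gives $\|w\|_{L^{14/3}}\lesssim\|w\|_Y$. Interpolating between $q=16/5$ and $q=\infty$, we also have
\begin{equation}\label{ref}
N^2\|P_Nw\|_{10/3}^{10/3}\lesssim\big(N\|P_Nw\|_V\big)^{\frac{16}5}\big(N^{-\frac32}\|P_Nw\|_{L^\infty_{t,x}}\big)^{\frac2{15}}.
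\end{equation}
The next estimate is also proved in the Appendix.

\begin{prop}\label{pB}
Let $B(v,u)=\int_I\int_\Omega|v|^{4/3}(|\nabla u|^2+|u|^2)$. Then $B(v,u)\lesssim\|v\|_X^{4/3}\|u\|_X^2$.
\end{prop}

Let $\mathcal DG=\int_{t_0}^te^{i(t-s)\Delta}G(s)\,ds$. By duality in $\ell^2(L^2)$, the $V$ norm of $P_N\mathcal DG$ is computed by testing $P_NG$ against functions $\sum_k1_{[t_{k-1},t_k)}e^{it\Delta}\phi_k$ with $\sum\|\phi_k\|_2^2\le1$. Such functions have bounded $V$ norm. Therefore
$$\|\mathcal DG\|_Y\lesssim\sup\Big|\int_I\langle G,(1-\Delta)w\rangle\,dt\Big|,$$
where $w$ has bounded spectrum and $\|w\|_Y\le1$.

Take $G=F(u)-F(v)$, which lies in $W^{1,10/9}_0(\Omega)$ at each time, and integrate by parts. With $g=|u|+|v|$,
$$|G|+|\nabla G|\lesssim g^{\frac43}\big(|u-v|+|\nabla(u-v)|\big)+|u-v|\,g^{\frac13}|\nabla v|.$$
We use the Cauchy-Schwarz inequality, together with
$$\iint|u-v|g^{1/3}|\nabla z|^2\le B(u-v,z)^{3/4}B(g,z)^{1/4}$$
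for $z=v$ and $z=w$. Proposition \ref{pB} then yields
\begin{equation}\label{map}
\|\mathcal D(F(u)-F(v))\|_Y\lesssim(\|u\|_X+\|v\|_X)^{\frac43}\|u-v\|_X.
\end{equation}

If $\|e^{it\Delta}u_0\|_{X(I)}\le\eta$ with $\eta$ small, the Duhamel map is a contraction on the ball of radius $\eta$ in $Y(I)$ centered at $e^{it\Delta}u_0$. This condition holds when $I$ is short, and also with $I=\R$ when the data is small. Uniqueness follows from \eqref{map}, since the $X$ norm of an element of $Y$ is small on short intervals. Theorem \ref{tloc} is proved.\qed

\subsection{Conservation and stability}
We now fix the $+$ sign. The quantity
$$\E(u)=\|u\|_{H^1}^2+\tfrac35\|u\|_{10/3}^{10/3}$$
is conserved. For the $L^2$ norm this is immediate. For the energy, note that on a compact interval $u_n=P_{\le n}u$ converges to $u$ in $Y$ and solves
\begin{equation}\label{reg}
i\partial_tu_n+\Delta u_n=F(u_n)+e_n,\qquad e_n=P_{\le n}F(u)-F(u_n)\to0\ \text{ in }L^2_{t,x}.
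\end{equation}
The energy increment of $u_n$ is bounded by $2|\int\langle F(u_n)-\Delta u_n,e_n\rangle dt|$. The first term tends to zero. So does the second, because $\int\langle\Delta P_{\le n}^2u,F(u)\rangle dt$ and $\int\langle\Delta u_n,F(u_n)\rangle dt$ have the same limit by Proposition \ref{pB}.

\begin{lemma}\label{lstab}
Let $v$ be a solution on a compact interval $I$, with $\E(v)\le A$ and $\|v\|_{Z(I)}\le\Lambda$.
\begin{enumerate}
\item[(a)] One has $\|v\|_{Y(I)}\le C(A,\Lambda)$.
\item[(b)] There is $\varepsilon(A,\Lambda)>0$ with the following property. Let $u$ be a solution on $I=[t_0,t_1]$, and set $z=e^{i(t-t_0)\Delta}(u-v)(t_0)$. If $\|z(t_0)\|_{H^1}^2\le A$ and $\|z\|_{Z(I)}\le\varepsilon$, then $\|u\|_{Z(I)}\le\Lambda+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cut $I$ into $C(\Lambda,\eta)$ intervals on which $\|v\|_Z\le\eta$. On each of them, \eqref{map} gives $y\lesssim A^{1/2}+(y^{7/8}\eta^{1/8})^{7/3}$ for $y=\|v\|_Y$. The norm $y$ depends continuously on the endpoint of the interval, because each $P_Nv$ is Lipschitz in time. For $\eta$ small depending on $A$, a continuity argument gives (a).

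For (b), let $w=u-v-z$, so that $w(t_0)=0$. By (a), we can cut $I$ into $C(A,\Lambda)$ intervals $[s_k,s_{k+1}]$ on which $\|v\|_X$ is at most a small absolute constant. Also $\|z\|_X\le\varepsilon':=CA^{7/16}\varepsilon^{1/8}$. On each interval,
$$\|w\|_Y\lesssim\|w(s_k)\|_{H^1}+\big(\|v\|_X+\varepsilon'+\|w\|_Y\big)^{\frac43}\big(\varepsilon'+\|w\|_Y\big).$$
By continuity and induction on $k$, we get $\|w\|_{Y(I)}\le C(A,\Lambda)\varepsilon'$.
\end{proof}
By (a), a solution with bounded $Z$ norm can be continued, and it scatters if the bound holds on $\R$.

\section{Global existence and scattering}
We assume now that $\Theta$ is of finite type, and we need two more facts.

\begin{prop}\label{papr}
If $\Theta$ is star-shaped, every solution satisfies $\|u\|_{L^{16/5}(I\times\Omega)}\le C(\E(u))$, uniformly in $I$.
\end{prop}
\begin{proof}
Let $I$ be compact. The functions $u_n$ in \eqref{reg} satisfy \eqref{laws} up to errors that tend to zero in the sense of distributions. They satisfy \eqref{vir} up to errors that tend to zero in $L^1(I)$.

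With $\xi=\nabla\langle x\rangle$, all terms on the right of \eqref{vir} are nonnegative. This bounds the integral of $|\nabla u_n|^2+|u_n|^2+|u_n|^{10/3}$ over $I\times\{|x|\le R\}$ by $C(R,\E(u))+o(1)$. Taking next a compactly supported $\xi$ equal to $\nu$ on $\partial\Omega$, we get $\|\mu_n\|\le C(\E(u))+o(1)$. Passing to a weak limit, $u$ satisfies \eqref{laws} with $\|\mu\|\le C(\E(u))$, and Proposition \ref{pma} applies.
\end{proof}

Call $f_n$ a \emph{concentrating sequence} if $f_n=N_n^{5/2}\psi(N_n(x-x_n))$, where $\psi\in C^\infty_c(\R^5)$, $N_n\to\infty$, and $f_n$ is supported in $\Omega$.

\begin{prop}\label{pext}
If $f_n$ is a concentrating sequence and $N_n^2t_n\to\infty$, then $\|e^{it_n\Delta}f_n\|_{10/3}=o(N_n)$.
\end{prop}
We prove this in Subsection \ref{sext}. We shall use repeatedly that, along a subsequence, the domains $N_n(\Omega-x_n)$ converge locally to $\R^5$, to a half-space, or to the empty set.

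\subsection{Proof of Theorems \ref{tglob} and \ref{tscat}}
Let $\tau=\infty$ if $\Theta$ is star-shaped, and $\tau=1$ otherwise. Define $\Lambda(A)$ as the supremum of $\|u\|_{Z(I)}$ over solutions with $\E(u)\le A$ on compact intervals of length at most $\tau$. By Lemma \ref{lstab}(a), it suffices to prove that $\Lambda(A)$ is always finite. It is finite for small $A$.

Suppose that $A_c=\sup\{A:\Lambda(A)<\infty\}$ is finite. Then there are solutions $u_n$ with $\E(u_n)\le A_c+1/n$, on intervals $I_n$ with $|I_n|\le\tau$, such that $I_n$ is a union of $k_n\to\infty$ consecutive intervals $I_n^k$ with $\|u_n\|_{Z(I_n^k)}=1$. Constants below may depend on $A_c$, and we pass to subsequences freely.

\subsubsection{Choice of a bubble}
On each $I_n^k$ the $Y$ norm of $u_n$ is bounded. By Sobolev's inequality, the frequencies $N\le N_0$ contribute $O(N_0^2|I_n^k|)$ to $\|u_n\|_Z^{10/3}$. By \eqref{ref}, there are therefore $t\in I_n^k$, $x\in\Omega$ and $N$ such that
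\begin{equation}\label{bub}
|P_Nu_n(t,x)|\ge cN^{3/2},\qquad N^2|I_n^k|\ge c.
\end{equation}
We claim that one of these triples, denoted $(t_n,x_n,N_n)$, satisfies
\begin{equation}\label{good}
N_n\to\infty,\qquad N_n^2\min_k|I_n^k|\ge c.
\end{equation}
If $\min_k|I_n^k|\to0$, take the triple of the shortest interval. Otherwise the lengths are bounded below, so that $\tau=\infty$. For $N\le N_0$, the function $\partial_tP_Nu_n$ is bounded by $C(N_0)$. By Bernstein's inequality, an interval whose triple has $N\le N_0$ then contributes at least $c(N_0)$ to $\iint|u_n|^{16/5}$. Proposition \ref{papr} bounds the number of such intervals for each $N_0$, and the claim follows.

Reversing time if necessary, we may assume that the number of intervals $I_n^k$ after $t_n$ tends to infinity.

\subsubsection{The Euclidean limit}
Set $U_n(t,x)=N_n^{-3/2}u_n(t_n+N_n^{-2}t,x_n+N_n^{-1}x)$, and let $\Omega_\infty$ be the limit of the domains $\Omega_n=N_n(\Omega-x_n)$. By \eqref{good}, $[t_n,t_n+TN_n^{-2}]$ meets $O(1+T)$ of the intervals $I_n^k$. Thus $U_n$ is bounded in $L^\infty\dot H^1\cap L^{14/3}_{t,x}$ on $[0,T]\times\R^5$, for every $T$.

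The equation bounds $\partial_tU_n$ in $H^{-1}_{\rm loc}(\Omega_\infty)$. Hence $U_n(t)\rightharpoonup U(t)$ in $\dot H^1(\R^5)$ for every $t\ge0$, with strong convergence in $L^2_{\rm loc}$. The limit vanishes outside $\Omega_\infty$ and solves the equation in $\Omega_\infty$. By \eqref{bub} and the kernel bound for $P_N$, we have $\int\langle x\rangle^{-10}|U_n(0,x)|\,dx\gtrsim1$. So $U(0)\ne0$.

If $\Omega_\infty$ is a half-space, extend $U$ as an odd function. In both cases $U$ solves the equation in $\R^5$. By Visan's theorem \cite{Vi}, the data $U(0)\in\dot H^1(\R^5)$ has a global solution $\tilde U\in C_t\dot H^1\cap L^{14/3}_{t,x}$ which scatters in $\dot H^1$.

We check that $U=\tilde U$. Both $F(U)$ and $F(\tilde U)$ lie in $L^\infty_tL^{10/7}_x$, so the endpoint Strichartz estimate \cite{KeT} places $U-\tilde U$ in $L^{14/5}_{t,x}$ on bounded intervals. The Strichartz estimate
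$$\|U-\tilde U\|_{14/5}\lesssim\big(\|U\|_{14/3}+\|\tilde U\|_{14/3}\big)^{4/3}\|U-\tilde U\|_{14/5},$$
applied on successive short intervals, gives $U=\tilde U$. Consequently $e^{-it\Delta_0}U(t)\to U_+$ in $\dot H^1$, and $U_+\ne0$ by conservation of energy.

\subsubsection{Removing the bubble}
Choose $\psi\in C_c^\infty(\Omega_\infty)$ with
$$\|\nabla\psi\|_2=1,\qquad\re\int\nabla U_+\cdot\nabla\bar\psi=2b>0.$$
Let $f_n$ be the corresponding concentrating sequence. For $T>0$, set
$$s_n=t_n+TN_n^{-2},\qquad\phi_n=N_n^{-1}e^{iTN_n^{-2}\Delta}f_n.$$
The compactness argument above, applied to the linear equation, shows that $e^{iT\Delta_{\Omega_n}}\psi\to e^{iT\Delta_{\Omega_\infty}}\psi$ weakly in $H^1$. The convergence is strong, since the norms are conserved. As $\|\phi_n\|_2\to0$, it follows that
$$\|\phi_n\|_{H^1}\to1,\qquad\lim_{T\to\infty}\lim_{n\to\infty}\re\langle u_n(s_n),\phi_n\rangle_{H^1}=2b.$$
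By Proposition \ref{pext} and a diagonal argument,
\begin{equation}\label{small}
\lim_{T\to\infty}\limsup_{n\to\infty}\ \sup_{t\ge0}\|e^{it\Delta}\phi_n\|_{10/3}=0.
\end{equation}
By Bernstein's inequality and \eqref{ref}, the same holds for $\|e^{it\Delta}\phi_n\|_{Z([0,\infty))}$.

Take $T$ large, and then $n$ large. Subtracting $b\phi_n$ from $u_n(s_n)$ lowers the square of the $H^1$ norm by at least $2b^2$. By \eqref{small}, it changes the potential energy as little as we wish. Hence
$$\E(u_n(s_n)-b\phi_n)\le A_c-b^2.$$
The solution $v_n$ with this data at time $s_n$ exists on $I_n\cap[s_n,\infty)$, and its $Z$ norm there is at most $\Lambda(A_c-b^2)$. This bound does not depend on $T$. For $T$ large enough, Lemma \ref{lstab}(b) therefore applies, and $\|u_n\|_{Z(I_n\cap[s_n,\infty))}$ is bounded.

But $[t_n,s_n]$ meets only $O(1+T)$ of the intervals $I_n^k$, while the number of intervals after $t_n$ tends to infinity. This contradiction proves both theorems.\qed

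\subsection{Proof of Proposition \ref{pext}}\label{sext}
We drop the index from $N_n$, and set $w(t)=e^{it\Delta}f_n$. We have $\|w\|_2\lesssim1$ and $\|\Delta w\|_2\lesssim N^2$. By Bernstein's inequality, the functions $N^{-5/2}w(t_n,\cdot/N)$ are thus bounded in $H^1(\R^5)\cap L^4$.

If they do not tend to zero in $L^{10/3}$, they do not tend to zero in $L^3$. By the usual concentration lemma \cite[Lemma I.1]{Li}, some translates then have a nonzero weak limit in $H^1$. This limit is supported in the limiting domain. It is therefore enough to prove that
\begin{equation}\label{pair}
\langle e^{it_n\Delta}f_n,g_n\rangle\to0
\end{equation}
for every concentrating sequence $g_n$ with the same scale $N$. Let $y_n$ be the centers of $g_n$. Along a subsequence, one of the three following cases occurs.

\subsubsection{One center goes to infinity}
By symmetry and time reversal, assume $D=|x_n|\to\infty$. Let $\chi\in C_c^\infty$ be equal to one near $\Theta$, and let $z=e^{it\Delta_0}f_n$. Since $\psi$ is a Schwartz function, on the support of $\chi$ we have
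$$|z|+N^{-1}|\nabla z|\lesssim N^{\frac52}\langle N^2t\rangle^{-\frac52}\big(1+ND/\langle N^2t\rangle\big)^{-10}.$$
Hence $\|\chi z\|_{L^\infty L^2}\lesssim D^{-5/2}$ and $\|[\Delta,\chi]z\|_{L^1L^2}\lesssim D^{-3/2}$. Duhamel's formula for $(1-\chi)z$ gives $\|w-z\|_{L^\infty L^2}\to0$. Finally $|\langle z(t_n),g_n\rangle|\lesssim(N^2t_n)^{-5/2}$, which proves \eqref{pair}.

In the two remaining cases, $x_n\to x$ and $y_n\to y$ in $\overline\Omega$.

\subsubsection{Short times: $Nt_n\to0$}
Choose a real $\varphi\in C_c^\infty(\R^5)$ with $\partial_\nu\varphi=0$ on $\partial\Omega$ and $\nabla\varphi(y)\ne0$. The field $R=\nabla\varphi\cdot\nabla$ is tangent to the boundary. So
$$\Gamma w=(\varphi-\varphi(x_n))w+2itRw$$
satisfies the Dirichlet condition. Moreover
$$(i\partial_t+\Delta)\Gamma w=(\Delta\varphi)w+2it[\Delta,R]w,$$
and the right side is $O(1+tN^2)$ in $L^2$ by elliptic regularity. Thus $\|\Gamma w(t)\|_2\lesssim N^{-1}+t+t^2N^2$. Since $\im(\bar w\,\Gamma w)=tR|w|^2$, we get
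$$N^{-1}\big\|R|w(t_n)|^2\big\|_1\lesssim(N^2t_n)^{-1}+N^{-1}+Nt_n\to0.$$
Any weak $H^1$ limit $\tilde w$ of $N^{-5/2}w(t_n,y_n+\cdot/N)$ therefore satisfies $\nabla\varphi(y)\cdot\nabla|\tilde w|^2=0$. As $|\tilde w|^2$ is integrable, $\tilde w=0$, and \eqref{pair} follows.

\subsubsection{Long times: $Nt_n\ge c$}
Let $\mathcal L$ be the set of $s\in\R$ such that a ray of length $|s|$ joins $x$ to $y$. It is compact, because $\Theta$ is non-trapping and uniform limits of rays are rays.

\begin{lemma}\label{lnull}
The set $\mathcal L$ has measure zero.
\end{lemma}
\begin{proof}
Since the boundary is of finite type, a ray of finite length is a finite union of segments and of geodesic arcs of $\partial\Omega$ \cite[\S24.3]{Ho}. The tangential part of its velocity is continuous at each junction. Subdivide the arcs into pieces shorter than the injectivity radius. We obtain points $z_0=x$, $z_1,\dots,z_k\in\partial\Omega$ and $z_{k+1}=y$, with consecutive points distinct.

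The length of the ray is $\sum_j\delta_j(z_j,z_{j+1})$, where each $\delta_j$ is either the Euclidean distance or the intrinsic distance of $\partial\Omega$. For fixed $k$ and $(\delta_j)$, this is a smooth function on an open subset of $(\partial\Omega)^k$. Continuity of the tangential velocity says that $(z_1,\dots,z_k)$ is a critical point. There are countably many such functions, and Sard's theorem concludes.
\end{proof}

Let $O$ be a bounded open neighborhood of $\mathcal L$. There are neighborhoods $V_x,V_y$ of $x,y$ such that, for $f\in H^1_0(\Omega)$ supported in $V_x$,
\begin{equation}\label{wave}
\|\cos(s\sqrt{-\Delta})f\|_{H^2(V_y\cap\Omega)}\le Ce^{-c|s|}\|f\|_{H^1},\qquad s\notin O.
\end{equation}
For large $|s|$, this is the exponential decay of waves, with a gain of one derivative, outside a non-trapping obstacle in odd dimension \cite[Ch.~X]{Va}, \cite[\S4.6]{DZ}. For bounded $s$, it follows from the closed graph theorem and the theorem of Melrose and Sj\"ostrand \cite{MS}, by which singularities travel only along rays.

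Let $W_n^0(s)=\langle\cos(s\sqrt{-\Delta})f_n,g_n\rangle$, which is uniformly bounded. Since $H^2\subset L^{10}$, $\|f_n\|_{H^1}\lesssim N$ and $\|g_n\|_{10/9}\lesssim N^{-2}$, estimate \eqref{wave} gives
\begin{equation}\label{out}
\|W_n^0\|_{L^1(\R\setminus O)}\lesssim N^{-1}.
\end{equation}

Fix $\varepsilon>0$ and an even $\beta\in C_c^\infty(\R\setminus\{0\})$ with $0\le\beta\le1$, equal to one on $[\varepsilon,1/\varepsilon]$. Put $\beta_N=\beta(\sqrt{-\Delta}/N)$. Then $\|(1-\beta_N^2)f_n\|_2\lesssim\varepsilon$. For high frequencies this follows from $\|\nabla f_n\|_2\lesssim N$, and for low frequencies from the heat kernel bound and $\|f_n\|_1\lesssim N^{-5/2}$. Constants may now depend on $\varepsilon$. Define
$$W_n(s)=\langle\cos(s\sqrt{-\Delta})\beta_Nf_n,g_n\rangle,\qquad k_n(t)=\langle e^{it\Delta}\beta_Nf_n,g_n\rangle.$$
By \eqref{ball}, $\|k_n\|_{L^2(\R)}\lesssim N^{-1}$. The functions $W_n$ and $k_n$ are the integrals of $\cos s\lambda$ and $e^{-it\lambda^2}$ against the same measure, which is supported where $\lambda\simeq N$. Plancherel's theorem thus gives
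$$\|W_n\|_{L^2(\R)}\lesssim N^{1/2}\|k_n\|_{L^2(\R)}\lesssim N^{-1/2}.$$
Also, $W_n$ is the convolution of $W_n^0$ with a Schwartz function at scale $1/N$. Applying \eqref{out} to a smaller neighborhood of $\mathcal L$, we get $\|W_n\|_{L^1(\R\setminus O)}\le C_ON^{-1}$. Hence
$$\|W_n\|_{L^1(\R)}\le C|O|^{1/2}N^{-1/2}+C_ON^{-1}.$$
By Lemma \ref{lnull}, $|O|$ can be taken arbitrarily small, so $\|W_n\|_{L^1}=o(N^{-1/2})$.

The Fourier transform of the even function $e^{-it\lambda^2}\beta(\lambda/N)$ is $O(t^{-1/2})$, by the one dimensional dispersive estimate. Fourier inversion gives
$$|\langle e^{it_n\Delta}\beta_N^2f_n,g_n\rangle|\lesssim t_n^{-1/2}\|W_n\|_{L^1}=o\big((Nt_n)^{-1/2}\big)=o(1).$$
Letting $\varepsilon\to0$ proves \eqref{pair}, and with it Proposition \ref{pext}.\qed

\section*{Appendix}
We prove \eqref{Lq} and Proposition \ref{pB}, using the following decomposition from \cite{KT} and \cite[Prop.~2.5]{HHK}. If $\|w\|_V=1$, then $w=\sum_{j\ge0}w^j$ uniformly in $L^2$, where
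$$w^j=\sum_k1_{I_{j,k}}(t)e^{it\Delta}\phi_{j,k}.$$
For each $j$ there are at most $C4^j$ disjoint intervals $I_{j,k}$, and $\|\phi_{j,k}\|_2\le C2^{-j}$. If $w$ has frequency $N$, so do the $\phi_{j,k}$.

For linear solutions, \eqref{Lq} follows from Theorem \ref{tlin} and Bernstein's inequality. Therefore
$$\|w^j\|_{L^q}\lesssim N^{\frac52-\frac7q}2^{-j(1-2/q)},$$
and summing in $j$ gives \eqref{Lq}. Note also that $w^j$ and its gradient are bounded pointwise by the $\ell^2$-valued linear solution $(e^{it\Delta}\phi_{j,k})_k$ and its gradient. This solution has $L^2$ norm $O(1)$.

Set $b=B^{1/2}$. It is subadditive in each argument, and $b^{3/2}$ is a seminorm in the first. Write $v_M=P_Mv$ and $u_N=P_Nu$, and let $c_M=M\|v_M\|_V$ and $d_N=N\|u_N\|_V$. H\"older's inequality gives
$$b(v_M,u_N)\lesssim\Big(\frac NM\Big)^{\frac25}\big(M^{\frac35}\|v_M\|_{10/3}\big)^{\frac23}N^{\frac35}\|u_N\|_{10/3}.\eqno{\rm(A.1)}$$
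Here $M^{3/5}\|v_M\|_{10/3}\lesssim\min(c_M,\|v\|_Z)$, and similarly for $u_N$.

Suppose $M\le N/C_0$, and decompose $v_M$ and $u_N$ as above. Each pair of pieces is estimated both by Theorem \ref{tbil} and by (A.1). This gives
$$b(v_M,u_N)\lesssim c_M^{\frac23}d_N\sum_{j,j'\ge0}\min\Big(\Big(\frac MN\Big)^{\frac16},\Big(\frac NM\Big)^{\frac25}2^{-\frac{j+j'}4}\Big)\lesssim\Big(\frac MN\Big)^{\frac18}c_M^{\frac23}d_N.$$
We take the geometric mean of this bound and (A.1), with weights $7/8$ and $1/8$. When $M>N/C_0$ we use (A.1) alone. Since $\frac7{64}-\frac1{20}>\frac1{20}$, in all cases
$$b(v_M,u_N)\lesssim\min\Big(\frac MN,\frac NM\Big)^{\frac1{20}}\big(c_M^{\frac78}\|v\|_Z^{\frac18}\big)^{\frac23}d_N^{\frac78}\|u\|_Z^{\frac18}.$$
Let $\tilde d_M=\sum_N\min(M/N,N/M)^{1/20}d_N^{7/8}$, so that $\|\tilde d\|_{\ell^{16/7}}\lesssim\|u\|_Y^{7/8}$. Summing first in $N$ and then in $M$,
$$b(v,u)^{\frac32}\lesssim\|v\|_Z^{\frac18}\|u\|_Z^{\frac3{16}}\sum_Mc_M^{\frac78}\tilde d_M^{\frac32}\lesssim\|v\|_Y^{\frac78}\|v\|_Z^{\frac18}\big(\|u\|_Y^{\frac78}\|u\|_Z^{\frac18}\big)^{\frac32}.$$
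The last step is H\"older's inequality, which applies because $\frac7{16}+\frac32\cdot\frac7{16}\ge1$. Finally, $b^{3/2}$ is a seminorm in $v$ and $b$ is a seminorm in $u$, so we may take the infimum over decompositions of $v$ and of $u$. This proves Proposition \ref{pB}.\qed

\end{document}
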